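\documentclass[12pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\s}{\mathsf{s}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\rn}[1]{\|#1\|_{\mathrm r}}
\begin{document}

\title{Universality of the local regime for block band matrices with blocks of logarithmic size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Hermitian Gaussian matrices made of $W\times W$ blocks indexed by a finite set $\Lambda$ (Wegner's orbital model). We prove that at every fixed energy in $(-2,2)$ all local correlation functions converge to those of GUE, provided $W\gg\R\log|\Lambda|$. Here $\R$ is a resistance of the network formed by the variances, and the network is arbitrary. On the $d$-dimensional torus of side $m$ the condition is $W\gg\log m$ for $d\ge3$, $W\gg\log^2m$ for $d=2$, and $W\gg m\log m$ for $d=1$. For $d\ge2$, earlier proofs of universality required $W$ to be a power of the matrix size. For a bounded number of blocks the condition is also necessary. We obtain the optimal sup-norm bound for the bulk eigenvectors as well.
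\end{abstract}

\section{Introduction}
Let $\Lambda$ be a set of $n\ge2$ sites with $W$ orbitals at each site, and let $N=nW$. Wegner's orbital model \cite{We} is the Hermitian $N\times N$ matrix $H_N$ whose entries are centered Gaussian variables with
\begin{equation}\label{H}
\E\{H_{j_1k_1,\alpha_1\beta_1}H_{j_2k_2,\alpha_2\beta_2}\}=\delta_{j_1k_2}\delta_{j_2k_1}\delta_{\alpha_1\beta_2}\delta_{\beta_1\alpha_2}\,S_{j_1k_1}/W .
\end{equation}
We call $S$ the profile. We assume that it is symmetric and irreducible, and that
\begin{equation}\label{S}
S_{jk}\ge0,\qquad\sum_kS_{jk}=1,\qquad S_{jj}\ge a
\end{equation}
for a fixed $a>0$. Otherwise $\Lambda$ and $S$ may depend on $W$ in any way. The main example is the block band matrix
\begin{equation}\label{torus}
\Lambda=(\mathbb Z/m\mathbb Z)^d,\qquad S=I+\alpha\Delta,\qquad 0<\alpha<1/4d,
\end{equation}
where $(\Delta f)_j=\sum_{k\sim j}(f_k-f_j)$.

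The limiting density of states is $\rho(\lambda)=(2\pi)^{-1}\sqrt{4-\lambda^2}$. Let $R_k$ be the $k$-point correlation function of the eigenvalues. Bulk universality at $\lambda_0\in(-2,2)$ means that for every $k$
\begin{equation}\label{Un}
\frac1{(N\rho(\lambda_0))^k}R_k\Big(\lambda_0+\frac{\xi_1}{N\rho(\lambda_0)},\dots,\lambda_0+\frac{\xi_k}{N\rho(\lambda_0)}\Big)\longrightarrow
\det\Big\{\frac{\sin\pi(\xi_i-\xi_j)}{\pi(\xi_i-\xi_j)}\Big\}_{i,j=1}^k
\end{equation}
against continuous functions with compact support. For (\ref{torus}) with fixed $\alpha$, this is conjectured to hold if $W\gg m$ for $d=1$, if $W\gg\log m$ for $d=2$, and with no restriction on $m$ for $d\ge3$ (see \cite{FM,DYYY3}). Here $W$ is always the size of a block, which is written $W^d$ in \cite{DYYY2,DYYY3,LY}.

T.~Shcherbina \cite{TSh} proved (\ref{Un}) for (\ref{torus}) with $k=2$, fixed $m$ and $\alpha$, and $|\lambda_0|<\sqrt2$. For $d=1$, universality was then obtained for $W\ge cN$ \cite{BEYY}, for $W\ge N^{3/4+\epsilon}$ \cite{BYY}, for $k=2$ and $W\ge Cm\log^5m$ \cite{SS}, and for $W\ge N^{1/2+\epsilon}$ \cite{YY,ER}. Ghosal and Remy \cite{GR} proved quantum unique ergodicity for $m/W\to0$. They also constructed the limiting process for $m/W\to\tau$ and showed that it tends to the sine process as $\tau\to0$. For the localized side see \cite{Dr,FZ}.

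For $d\ge2$, universality is known when $W\ge N^\epsilon$ \cite{DYYY2,DYYY3}. The work closest to ours is that of Lai and Yang \cite{LY}. For $d=2$ and $W\ge(\log N)^{2+\epsilon}$ they proved a local law and the bound $(\log W)^{10}\log^2N/N$ for the squared entries of the bulk eigenvectors. Their theorems do not address eigenvalue statistics.

The geometry enters our results through one number. Put $L=I-S$ and
\begin{equation}\label{R}
r(\theta)=\max_j\,(e^{-\theta L})_{jj}-\frac1n,\qquad \R=1+\int_0^\infty r(\theta)\,d\theta .
\end{equation}
If $S$ is translation invariant, $2(\R-1)$ is the mean effective resistance between two sites of the network with conductances $S_{jk}$.

\begin{theorem}\label{t:1}
Let $H_N$ be given by (\ref{H}) -- (\ref{S}). If $\R\log n/W\to0$, then (\ref{Un}) holds for every $k$ and every $\lambda_0\in(-2,2)$.
\end{theorem}

\begin{theorem}\label{t:2}
Let $n$ stay bounded as $W\to\infty$, and let $\lambda_0\in(-2,2)$. Then (\ref{Un}) holds for all $k$ if and only if $W/\R\to\infty$.
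\end{theorem}

\begin{theorem}\label{t:3}
For any $\kappa,A>0$ there is $C=C(a,\kappa,A)$ with the following property. If $W\ge C\R\log N$, then with probability at least $1-N^{-A}$ every unit eigenvector $\e$ of $H_N$ with eigenvalue in $[-2+\kappa,2-\kappa]$ satisfies $\max_{j,\beta}|\e_{j\beta}|^2\le C\log N/N$.
\end{theorem}

\noindent\textit{Remarks}
\begin{enumerate}
\item For (\ref{torus}), $\alpha\R$ is of order $m$, $\log m$ and $1$ for $d=1$, $d=2$ and $d\ge3$. So Theorem \ref{t:1} applies when
\[
\alpha W\gg m\log m\ \ (d=1),\qquad \alpha W\gg\log^2m\ \ (d=2),\qquad \alpha W\gg\log m\ \ (d\ge3).
\]
For fixed $m$, universality holds exactly when $\alpha W\to\infty$. A related transition for deterministic couplings is studied in \cite{SYY}.
\item The bound in Theorem \ref{t:3} has the same order as for GUE.
\item For $n\to\infty$, Theorem \ref{t:1} falls short of the conjecture by the factor $\log n$, which we have not been able to remove. It arises because we control the resolvent at all sites at once. For $d=2$, the uniform entrywise local law is known to fail when $\log N\le W\le(\log N)^{2-\epsilon}$ \cite{LY}.
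\end{enumerate}

We follow the resolvent along a matrix Brownian motion, as in \cite{SW,YY}. The idea of closing such estimates with the operator and Hilbert--Schmidt norms of the blocks of the resolvent is due to \cite{LY}. We combine it with three devices. The spectral parameter is random and site-dependent, and imitates the subordination function of free convolution \cite{Bi}. Transport is measured by a Dirichlet form, whose inverse is controlled by a matrix martingale (compare \cite{KS}). Nash's argument \cite{Na} then converts this control into pointwise bounds. Universality follows from the characterization of the sine process by loop equations, due to Bourgade and Huang \cite{BH}.

Section 2 constructs the flow, and Section 3 contains estimates at a fixed time. Theorem \ref{t:1} is proved in Section 4, and Theorems \ref{t:2} and \ref{t:3} in Section 5. The Appendix states the results that we quote.

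\subsection{Notation}
We fix $\kappa>0$ with $|\lambda_0|\le2-\kappa$. Constants $C,c>0$ depend only on $a$ and $\kappa$, and on the order of a moment when that order is fixed.
\begin{itemize}
\item $P_j$ is the projection onto the block $j$, and $A_{jk}=P_jAP_k$ for an $N\times N$ matrix $A$. We write $\|A\|$ for the operator norm and $|A|$ for the Hilbert--Schmidt (or Euclidean) norm. Also $\Re A=(A+A^*)/2$ and $\Im A=(A-A^*)/2i$.
\item A vector $f\in\mathbb C^\Lambda$ is identified with $\sum f_jP_j$, so $\|f\|=\max|f_j|$. Its $\ell^1$ and $\ell^2$ norms are $\|f\|_1$ and $\|f\|_2$.
\item For an $n\times n$ matrix, $\rn A=\max_j\sum_k|A_{jk}|$.
\item $\Pi$ is the projection onto $\one^\perp\subset\mathbb C^\Lambda$, and $L^{-1}$ is the inverse of $L$ on $\one^\perp$, extended by zero. By positive definiteness,
\begin{equation}\label{heat}
(e^{-\theta L})_{jk}\le n^{-1}+r(\theta),\qquad |(L^{-1})_{jk}|\le\R .
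\end{equation}
\item $\m(z)$ is the Stieltjes transform of $\rho$, so $\m^2+z\m+1=0$.
\item $G(z)=(H_N-z)^{-1}$. For any resolvent $G$ we put
\[
g_j=\frac{\Tr G_{jj}}W,\qquad v_j=\Im g_j,\qquad T_{jk}=\frac{|G_{jk}|^2}W,\qquad T^+_{jk}=\frac{\Tr G_{jk}G_{kj}}W .
\]
Note that $|T^+_{jk}|\le(T_{jk}+T_{kj})/2$. For $G=G(z)$, the $j$-th row and the $j$-th column of $T$ both sum to $v_j/\Im z$.
\end{itemize}

\section{Stochastic representation}
Take a small $\delta>0$ and a number $\ell$ such that
\begin{equation}\label{hyp}
\ell\ge1+\log n,\qquad W\ge\delta^{-40}\R\ell,
\end{equation}
and set
\begin{equation}\label{par}
K=\delta^{-20}\ell,\quad p=\delta^5K,\quad z_*=\lambda_0+iK/N,\quad \m=\m(z_*),\quad\nu=\Im\m,\quad\Psi=\nu W/K .
\end{equation}
Then $\nu\ge c$ and $\Psi\ge c\delta^{-20}\R$. We represent $G(z_*)$, up to a small correction, as the final value of a diffusion.

Let $\{X_\beta\}$ be a basis of the block-diagonal Hermitian matrices, orthonormal for the product $W\Tr XX'$. Then
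\begin{equation}\label{X}
\sum_\beta X_\beta AX_\beta=W^{-1}\sum_j(\Tr A_{jj})P_j,\qquad\sum_\beta|\Tr X_\beta A|^2=W^{-1}\sum_j|A_{jj}|^2 .
\end{equation}
Let $H(0)$ have the profile $S-\delta I$, and let $B_\beta$ be independent Brownian motions. For $0\le t\le\delta$ put
\[
H(t)=H(0)+\sum_\beta B_\beta(t)X_\beta,\qquad z(t)=z_*+(\delta-t)\m,\qquad s=s(t)=(n\Psi)^{-1}+\delta-t .
\]
Then $H(\delta)$ has the law of $H_N$, and $\Im z(t)=\nu s$. For a process $\gamma(t)\in\mathbb C^\Lambda$ define
\[
G=(H(t)-z(t)-s\gamma)^{-1},\qquad u=g-\m-\gamma,\qquad x=s\rn{T^+},\qquad\chi=1/\max\{1,4x\}.
\]
We choose $\gamma$ as the solution of
\begin{equation}\label{gamma}
d\gamma=\sum_\beta\gamma_\beta\,dB_\beta+u\,\frac{dt}s,\qquad\gamma(0)=0,
\end{equation}
where
\[
\gamma_\beta=(I-\chi sT^+)^{-1}\mu_\beta,\qquad \mu_{\beta,j}=-W^{-1}\Tr P_jGX_\beta G .
\]
The coefficients are locally Lipschitz on $\{\|\gamma\|<\nu\}$, so a strong solution exists until $\gamma$ leaves this set. The purpose of this choice is that $u$ receives no noise while $x\le1/4$.

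\begin{proposition}\label{p:flow}
Put $Y_\beta=X_\beta-s\gamma_\beta$, $\,U=2u+\sum_\beta(Y_\beta GY_\beta-X_\beta GX_\beta)$ and $y=1+\Im\gamma/\nu$. Then
\begin{align}
dG&=-\sum_\beta GY_\beta G\,dB_\beta+GUG\,dt,\label{dG}\\
du_j&=(1-\chi)\sum_\beta(sT^+\gamma_\beta)_j\,dB_\beta+\big(W^{-1}\Tr P_jGUG-u_j/s\big)\,dt,\label{du}\\
\Im G&=\nu s\,GyG^*=\nu s\,G^*yG.\label{ward}
\end{align}
\end{proposition}
\begin{proof}
By (\ref{gamma}), $d(H-z-s\gamma)=\sum Y_\beta dB_\beta+(g-2u)dt$. It\^o's formula and the identity $\sum X_\beta GX_\beta=g$ give (\ref{dG}). The coefficient of $dB_\beta$ in $dg$ is $\mu_\beta+sT^+\gamma_\beta$, and subtracting (\ref{gamma}) gives (\ref{du}). Finally, (\ref{ward}) is the resolvent identity, since $\Im(z(t)+s\gamma)=\nu sy$.
\end{proof}

\section{Preliminary results}
In this section $H$ has any symmetric profile satisfying (\ref{S}) with $a/2$ in place of $a$. The parameter $z=\lambda+i\eta$ is deterministic, with $|\lambda|\le2-\kappa/2$. We write $G=(H-z)^{-1}$, $\m=\m(z)$ and $u=g-\m$. The results apply to $H(t)$ and $z(t)$ after both are divided by $\varsigma=(1-\delta+t)^{1/2}$, because $\m(z(t)/\varsigma)=\varsigma\m(z_*)$.

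We have $|1-\m^2S_{jj}|-\sum_{k\ne j}S_{jk}\ge S_{jj}(1-\Re\m^2)\ge c$. By diagonal dominance,
\begin{equation}\label{stab}
\rn{(I-\m^2S)^{-1}}\le C .
\end{equation}
Write $H=\sum h_\iota X'_\iota$ with deterministic matrices $X_\iota'$ and independent standard Gaussians $h_\iota$. For a matrix function $F(H)$ put
\[
\xi[F]=W^{-1}\sum_\iota(h_\iota-\partial/\partial h_\iota)\Tr X'_\iota F .
\]
Integration by parts gives $\E\,\xi[F]=0$. Since $\sum X'_\iota AX'_\iota=W^{-1}\sum_{j,k}S_{jk}(\Tr A_{kk})P_j$, we find
\begin{align}
\xi_j:=\xi[GP_j]&=1+zg_j+g_j(Sg)_j=-\m^{-1}((I-\m^2S)u)_j+u_j(Su)_j,\label{xi1}\\
\xi_{jk}:=\xi[GP_kGP_j]&=I_{jk}g_j+(z+(Sg)_j)T^+_{jk}+g_j(ST^+)_{jk},\label{xi2}\\
\xi[GP_kG^*P_j]&=I_{jk}\bar g_j+(z+(Sg)_j)T_{jk}+\bar g_j(ST)_{jk}.\label{xi3}
\end{align}
We bound these quantities by a change of variables. Arguments of this Mermin--Wagner type were used for band matrices in \cite{CPSS,Dr}.

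\begin{lemma}\label{l:tr}
Let $F$ be smooth and bounded. For $\omega\in\{\pm1,\pm i\}$ consider the equation
\[
dH/d\theta=-\Re\Big(\omega\sum_{k,l}S_{kl}P_kFP_l\Big).
\]
Suppose that for each $\omega$, along every solution starting in an event $\mathcal A$, the value of $\xi[F]$ changes by at most $\epsilon/4$ for $\theta\le\theta_0$. Then $\PP\{\mathcal A,\ |\xi[F]|>\epsilon\}\le4\exp(-W^2\theta_0\epsilon/4)$.
\end{lemma}
\begin{proof}
In coordinates the equation is $dh_\iota/d\theta=-W\Re(\omega\Tr X_\iota'F)$. So the product of the Gaussian density and the Jacobian has logarithmic derivative $W^2\Re(\omega\xi[F])$. At time $\theta_0$, the image of $\mathcal A\cap\{\Re(\omega\xi[F])>\epsilon/2\}$ therefore has at least $e^{W^2\theta_0\epsilon/4}$ times the probability of this set. The four sets cover the event in question.
\end{proof}

\begin{lemma}\label{l:crude}
For $0<\eta\le1$ and $q\ge1+\log n$,
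\[
(\E\|u\|^q)^{1/q}\le C\sqrt q/(W\eta)+Cq/(W\eta)^2,
\]
where $C$ does not depend on $q$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{l:tr} with $F=GP_j$ and $\mathcal A=\{\|g\|\le2\}$. Along the solutions $|dg_k/d\theta|\le v_k/\eta^2$, so we may take $\theta_0=c\epsilon\eta^2$. (Only $\epsilon\le C$ matters, since $\xi_j$ is bounded on $\mathcal A$.) Thus, for $\eta\le C$,
\[
\PP\{\|g\|\le2,\ |\xi_j|>\epsilon\}\le4\exp(-c(W\eta\epsilon)^2).
\]
By (\ref{stab}) and (\ref{xi1}) there is $c_0\in(0,1)$ such that $\|u\|\le c_0$ implies $\|u\|\le C\max|\xi_j|$. Put $\eta_k=(1+c_0/8)^k\eta$, stopping at the first $\eta_k\ge4/c_0$. The variable
\[
Y=\max_{j,k}W\sqrt{\eta\eta_k}\,|\xi_j(\eta_k)|\,\one\{\|g(\eta_k)\|\le2\}
\]
satisfies $(\E Y^{2q})^{1/2q}\le C\sqrt q$. The spectral theorem gives, for $\eta'\le\eta''$,
\begin{equation}\label{mono}
|g_j(\eta')-g_j(\eta'')|\le(\eta''/\eta'-1)\,v_j(\eta''),
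\end{equation}
and the same holds for $\m$.

At the last $\eta_k$ we have $\|u\|\le c_0/2$. If $\|u(\eta_{k+1})\|\le c_0/2$, then $\|u(\eta_k)\|\le c_0$ by (\ref{mono}), and hence $\|u(\eta_k)\|\le CY/(W\sqrt{\eta\eta_k})$. If this bound is at most $c_0/2$ at every step, we reach $\|u(\eta)\|\le CY/(W\eta)$. Otherwise we stop at an index $k$ with $\|g(\eta_k)\|\le2$ and $\eta_k/\eta\le C(Y/W\eta)^2$. Then (\ref{mono}) gives $\|u(\eta)\|\le C(Y/W\eta)^2$.
\end{proof}

\begin{lemma}\label{l:plus}
Let $0<\eta\le1$, $1\le\Phi\le W$, and let $\delta$ be small. Outside an event of probability $Cn^3\exp(-c\delta^2W/\Phi)$, the bounds $\|u\|\le\delta$ and $\max\|G_{jk}\|\le\Phi$ imply
\[
\rn{T^+}\le C+C\delta/\eta,\qquad \max|T^+_{jk}|\le C+C\delta\big(\max T_{jk}+(n\eta)^{-1}\big).
\]
\end{lemma}
\begin{proof}
Fix $j,k$ and put $\vartheta=\vartheta_{jk}=\sum_l(I+S)_{lj}(T_{lk}+T_{kl})$. Let $\mathcal A$ be the event that the two assumed bounds hold and $\vartheta\le\vartheta_0$, where $\vartheta_0\ge I_{jk}$ is a number. Apply Lemma \ref{l:tr} with $F=GP_kGP_j$. Along the solutions
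\[
\dot G=G\,\Re\Big(\omega\sum_lS_{lj}G_{lk}G_{kj}\Big)\,G,\qquad\sum_lS_{lj}|G_{lk}||G_{kj}|\le W\vartheta .
\]
As long as the blocks of $G$ have norm at most $2\Phi$, we get for all sites $i,i'$
\[
\|\dot G_{ii'}\|\le C\Phi^2W\vartheta,\qquad|\dot g_i|\le C\Phi^2\vartheta,\qquad|\dot G_{ik}|+|\dot G_{ki}|\le C\Phi(W\vartheta)^{3/2}.
\]
Hence $|\dot\vartheta|+|\dot\xi_{jk}|\le C\Phi W\vartheta_0^2$ as long as also $\vartheta\le2\vartheta_0$ and $\|g\|\le3$. These three restrictions persist up to $\theta_0=c\delta/(\Phi W\vartheta_0)$. So
\[
\PP\{\mathcal A,\ |\xi_{jk}|>\delta\vartheta_0\}\le4\exp(-c\delta^2W/\Phi).
\]
Under the assumed bounds $\sum_k\vartheta_{jk}\le C/\eta$. Taking the $O(1+\log n)$ values $\vartheta_0=2^i(I_{jk}+(n\eta)^{-1})$, we obtain outside the exceptional event
\[
|\xi_{jk}|\le2\delta\big(\vartheta_{jk}+I_{jk}+(n\eta)^{-1}\big)\quad\hbox{for all }j,k.
\]
By (\ref{xi2}), $(\xi_{jk})=\mathrm{diag}\,g-\m^{-1}(I-\m^2S+A)T^+$ with $\rn A\le C\delta$. It remains to solve for $T^+$ using (\ref{stab}).
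\end{proof}

\section{Proof of Theorem \ref{t:1}}
The theorem is a consequence of the following two statements. The first is used to prove the second.

\begin{theorem}\label{t:4}
There is $\delta_0=\delta_0(a,\kappa)>0$ such that for $\delta\le\delta_0$, under (\ref{hyp}) -- (\ref{par}), the following holds with probability at least $1-e^{-\ell/\delta}$. For $G=G(z_*)$ and all $j,k$,
\[
|g_j-\m|\le\delta,\qquad\|G_{jk}\|\le2\delta^{-3}\Psi,\qquad T_{jk}\le(1+C\delta)\Psi,\qquad|T^+_{jk}|\le C\delta\Psi .
\]
\end{theorem}

\begin{theorem}\label{t:5}
Let $\R\log n/W\to0$, and let either $n\to\infty$ or $n$ be constant. There is a real random variable $\zeta$, independent of $H_N$, with $\sup\zeta^2/n\to0$, such that $\s(w)=\lambda_0/2+N^{-1}\Tr G(\lambda_0+(\zeta+w)/N)$ satisfies
\begin{equation}\label{loop}
\E\Big\{\big(\s(w_1)^2+\pi^2\rho(\lambda_0)^2\big)\prod_{i=2}^k\s(w_i)+\sum_{i=2}^k\partial_{w_i}\frac{\s(w_1)-\s(w_i)}{w_1-w_i}\prod_{i'\ne1,i}\s(w_{i'})\Big\}\to0
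\end{equation}
for every $k\ge1$, uniformly for $w_i$ in compact subsets of $\mathbb C\setminus\mathbb R$.
\end{theorem}

Indeed, by passing to subsequences we may assume that one of the two cases of Theorem \ref{t:5} holds. Put $\rho=\rho(\lambda_0)$ and $x_i=N(\lambda_i-\lambda_0)$, where $\lambda_i$ are the eigenvalues. Proposition \ref{p:BH}, applied to $(\pi\rho)^{-1}\s(w/\pi\rho)$, shows that the points $\rho(x_i-\zeta)$ converge in law to the sine process. For given $\zeta$, the relative entropy of $H_N-\zeta/N$ with respect to $H_N$ is $\sum_j\zeta^2W^2/(2N^2S_{jj})\le\zeta^2/(2an)$, which tends to zero. So the points $\rho x_i$ have the same limit. By Proposition \ref{p:Mi} their number in any bounded interval has bounded moments of all orders. This gives (\ref{Un}).

\subsection{Proof of Theorem \ref{t:4}}
We use the flow of Section 2, with $\delta$ small enough. Call an event \emph{likely} if its complement has probability at most $e^{-cp}$. Since $p=\delta^{-15}\ell$, an intersection of $(nK)^C$ likely events is likely. Put
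\[
\Phi=\min\{\delta^{-3}\Psi,\ 2/(\nu s)\},\qquad\sigma=\Phi/W .
\]
These functions are deterministic and nondecreasing in $t$. The range of $\log s$ on which $\Phi$ is constant has length at most $\ell$. Therefore
\begin{equation}\label{sig}
\sigma\le\frac{\delta^{-3}}K,\qquad\int_0^\delta\sigma\,\frac{dt}s\le C\delta^{17},\qquad\int_0^\delta\sigma^2\,\frac{dt}s\le\frac{C\delta^{14}}K .
\end{equation}
Define a real symmetric $n\times n$ matrix $D$ by
\begin{equation}\label{D}
\langle f,Df\rangle=\frac12\sum_{j,k}y_jy_kT_{jk}(f_j-f_k)^2=\frac{|F_f|^2}{2W},\qquad F_f=y^{1/2}[G,f]\,y^{1/2},\quad f\in\mathbb R^\Lambda .
\end{equation}
On $\one^\perp$ put $\Gamma=D^{-1}$ and $M=s^{-1}+\delta^{-3}L^{-1}$.

\medskip\noindent\textbf{Initial data.}
By Lemma \ref{l:crude} with $q=p$, it is likely that $\|u(0)\|\le\delta^{10}$. Also $\|G(0)\|\le C/\delta$.

In Wick's expansion of $\E\Tr H(0)^{2W}$, the sum over sites is at most $n$ for each pairing, as one sees by summing along a spanning tree. So this moment is at most $n$ times the same moment of a $W\times W$ GUE matrix, hence at most $nWC^{2W}$ (this comparison is taken from \cite{BvH}). Thus $\|H(0)\|\le C$ is likely. It is also likely that $|H_{jk}|^2\ge WS_{jk}/2$ for all $j\ne k$. Since $[H,f]=-(H-z)[G,f](H-z)$, these bounds give $D(0)\ge cL$, and so $\Gamma(0)\le\delta^{-3}s^2L^{-1}$. From now on we assume that $H(0)$ has all these properties.

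\medskip\noindent\textbf{The stopping time.}
Let $\tau$ be the first time at which one of the following conditions fails, and let $\tau=\delta$ if none does:
\begin{itemize}
\item[(A)] $\|\gamma\|+\|u\|+\int_0^t\|u\|\,dt'/s<\delta^6$, and $\int_0^t\one\{x>1/4\}\,dt'/s<1/K$;
\item[(B)] $\Gamma<(1+\delta)s^2M$;
\item[(C)] $T_{jk}<2\Psi$ and $\|G_{jk}\|<\delta^{-3}\Psi$ for all $j,k$.
\end{itemize}
We shall show that it is likely that all these strict inequalities hold at time $\tau$. By continuity this forces $\tau=\delta$.

Everything below is for $t\le\tau$. Put $\varepsilon=\|u\|+\sigma$, so that $\int_0^\tau\varepsilon\,dt/s\le2\delta^6$. From (\ref{ward}) we get
\begin{gather}
\|G\|\le C/s,\qquad\|G_{jk}\|\le\Phi,\qquad\|P_jG\|^2+\|GP_j\|^2\le C\Phi/s,\label{ap1}\\
s\sum_kT_{jk}y_k=s\sum_kT_{kj}y_k=v_j/\nu=y_j+O(\|u\|),\qquad y_j=1+O(\delta^6).\label{ap2}
\end{gather}
In particular $x\le C$. By (\ref{X}), $\sum_\beta|\mu_{\beta,j}|^2=W^{-3}\sum_k|G_{kj}G_{jk}|^2\le C\sigma^2/s$. Since $\rn{\chi sT^+}\le1/4$, Minkowski's inequality gives the same bound for $\gamma_\beta$. Thus
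\begin{equation}\label{ap3}
\Big\|\sum_\beta X_\beta(GG^*+G^*G)X_\beta\Big\|\le\frac Cs,\qquad\max_j\sum_\beta|s\gamma_{\beta,j}|^2\le Cs\sigma^2,\qquad\|U-2u\|\le C\sigma .
\end{equation}
The last bound follows from the first two by the operator Cauchy--Schwarz inequality.

Let $G^\circ=(H(t)-z(t))^{-1}$, and mark the quantities built from it by a circle. We have $G^\circ-G=GAG$ with $A=-s\gamma(1+Gs\gamma)^{-1}$ and $\|A\|\le2\delta^6s$. By (\ref{ap1}) and (\ref{ap2}),
\begin{equation}\label{cmp}
\begin{gathered}
\|G^\circ_{jk}\|\le2\Phi,\qquad|G^\circ_{jk}-G_{jk}|^2\le C\delta^{12}W\Phi,\\
\|g^\circ-g\|\le C\delta^6,\qquad\rn{T^{+\circ}-T^+}\le C\delta^6/s .
\end{gathered}
\end{equation}

\medskip\noindent\textbf{Step 1: condition (A).}
Fix $t$ and apply Lemma \ref{l:plus} to $G^\circ$. By (\ref{cmp}) and $\delta^2/\sigma\ge p$,
\[
\PP\{t\le\tau,\ x>1/4\}\le Cn^3e^{-c\delta^2/\sigma}\le e^{-c'p}\sigma .
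\]
By (\ref{sig}) and Markov's inequality, it is likely that the second integral in (A) is at most $1/(2K)$ at time $\tau$.

Let $\mathcal M$ be the martingale part of (\ref{du}), stopped at $\tau$. It moves only when $x>1/4$, so the quadratic variation of $\mathcal M_j(t)$ is at most $C\sigma(t)^2/K$. Therefore
\[
(\E\|\mathcal M(t)\|^p)^{1/p}\le Cn^{1/p}\sqrt{p/K}\,\sigma(t)\le\sigma(t).
\]
By Minkowski's and Markov's inequalities, it is likely that $\|\mathcal M(\tau)\|+\int_0^\tau\|\mathcal M\|\,dt/s\le C\delta^{17}$. The drift in (\ref{du}) equals $(2sT^+u-u+O(\sigma))/s$. So $\tilde u=u-\mathcal M$ satisfies
\[
s\,\frac d{dt}\|\tilde u\|\le-\frac12\|\tilde u\|+C\big(\|\mathcal M\|+\sigma+\one\{x>1/4\}\big).
\]
Integration gives $\|u(\tau)\|+\int_0^\tau\|u\|\,dt/s\le C\delta^{10}$. The martingale part of $\gamma_j$ has quadratic variation at most $C\delta^{14}/K$. By (\ref{exp}), it is likely that $\|\gamma(\tau)\|\le C\delta^9$. Thus (A) holds at time $\tau$.

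\medskip\noindent\textbf{Step 2: condition (B).}
Write
\[
dF_f=\sum_\beta(F^0_{f,\beta}+F^1_{f,\beta})\,dB_\beta+F^2_f\,dt,\qquad F^0_{f,\beta}=-y^{1/2}[GX_\beta G,f]\,y^{1/2}.
\]
The matrix $f$ commutes with $X_\beta$, $\gamma_\beta$, $u$ and $y$. So the commutator of $f$ with a term of (\ref{dG}) is a sum of terms in which one factor $G$ is replaced by $[G,f]$. The entries of $y^{1/2}$ have drift $O(\varepsilon/s)$ and quadratic variation $O(\sigma^2/s)\,dt$. Hence (\ref{ap1}) and (\ref{ap3}) give
\begin{equation}\label{F}
\sum_\beta|F^0_{f,\beta}|^2\le\frac Cs|F_f|^2,\qquad\sum_\beta|F^1_{f,\beta}|^2\le\frac{C\sigma^2}s|F_f|^2,\qquad|F^2_f|\le\frac{C\varepsilon}s|F_f| .
\end{equation}
Here the terms coming from $G[U,f]G$ are estimated as in
\[
\Big|\sum_\beta GX_\beta[G,f]\,s\gamma_\beta G\Big|^2\le\sum_\beta|GX_\beta[G,f]|^2\cdot\Big\|\sum_\beta s^2G^*\gamma_\beta^*\gamma_\beta G\Big\|\le\frac{C\sigma^2}{s^2}|F_f|^2,
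\]
or by the adjoint form of this inequality.

Write $dD=D'dt+\sum D_\beta dB_\beta$. By (\ref{F}), up to an error $O(\varepsilon/s)\langle f,Df\rangle$, the form $\langle f,D'f\rangle$ equals
\[
\frac1{2W}\sum_\beta|F^0_{f,\beta}|^2=\frac12\sum_{j,l,k}y_jT_{jl}T_{lk}y_k\big((f_j-f_l)-(f_k-f_l)\big)^2 .
\]
Expand the square. By (\ref{ap2}), the two squares contribute $s^{-1}(2+O(\|u\|))\langle f,Df\rangle$. The cross term is $-\sum_lb_lb_l'$, where
\[
b_l=\sum_jy_jT_{jl}(f_j-f_l),\qquad b_l'=\sum_kT_{lk}y_k(f_k-f_l),\qquad b_l+b_l'=-2(Df)_l/y_l .
\]
Since $b_lb_l'\le(b_l+b_l')^2/4$, we obtain
\begin{equation}\label{drift}
D'\ge s^{-1}(2-C\varepsilon)D-(1+C\delta^6)D^2 .
\end{equation}

Next we prove that
\begin{equation}\label{var}
\sum_\beta D_\beta\Gamma D_\beta\le\frac{C\delta^{-3}\sigma}{Ks}\,D .
\end{equation}
Take a basis $\{h_i\}$ of $\one^\perp$ which is orthonormal for $D$. Then $\Gamma=\sum h_ih_i^t$, and we must bound $\sum_{\beta,i}\langle f,D_\beta h_i\rangle^2$. The expression $\Tr[A,f]^*[A',h]$ is symmetric in $f$ and $h$ for any $A,A'$. Therefore
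\[
\langle f,D_\beta h\rangle=W^{-1}\Re\Tr F_h^*F^1_{f,\beta}-W^{-1}\Re\Tr X_\beta G[h,Q]G,\qquad Q=y^{1/2}F_f^*y^{1/2}.
\]
The matrices $F_{h_i}/\sqrt{2W}$ are orthonormal. By Bessel's inequality and (\ref{F}), the first term contributes at most $C\sigma^2s^{-1}\langle f,Df\rangle$. By (\ref{X}), the second contributes at most a constant times
\begin{equation}\label{var2}
W^{-3}\sum_k\Big(\|\Gamma\circ(G^*P_kG)\|\,|QGP_k|^2+\|\Gamma\circ(GP_kG^*)\|\,|P_kGQ|^2\Big).
\end{equation}
Here $\Gamma\circ A=\sum_ih_iAh_i=\sum_{j,k}\Gamma_{jk}A_{jk}$. For $A\ge0$ this Schur product is monotone in both factors. By (B) we have $\Gamma\le2sI+2s^2\delta^{-3}L^{-1}$, so (\ref{heat}) gives
\[
\|\Gamma\circ A\|\le2s\max_j\|A_{jj}\|+2s^2\delta^{-3}\R\|A\| .
\]
For the two matrices in (\ref{var2}), the right side is at most $Cs\Phi\delta^{-3}\Psi$ by (\ref{ap1}). Finally $|QG|^2+|GQ|^2\le CWs^{-2}\langle f,Df\rangle$. This proves (\ref{var}).

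By It\^o's formula, (\ref{drift}) and (\ref{var}), the drift of $s^{-2}\Gamma$ is at most $C\varepsilon s^{-1}(s^{-2}\Gamma)+(1+C\delta^6)s^{-2}$. Integrate this bound, using (B), the bound on $\Gamma(0)$, and the fact that $M$ increases with $t$. We get
\[
s^{-2}\Gamma\le(1+C\delta^6)M+\mathcal N,\qquad d\mathcal N=-s^{-2}\sum_\beta\Gamma D_\beta\Gamma\,dB_\beta,\quad\mathcal N(0)=0.
\]
The process $Z=M^{-1/2}\mathcal NM^{-1/2}$ has the form required in Lemma \ref{l:mat}, with $A=(2s^2M)^{-1}$. By (B), $M^{-1}\le2s^2D$ and $\Gamma\le2s^2M$. So (\ref{var}) gives $\sum Z_\beta^2\le C\delta^{-3}\sigma/(Ks)$, and the integral of this bound is at most $C\delta^{14}/K$. By Lemma \ref{l:mat}, it is likely that $\|Z(\tau)\|\le\delta/2$. Thus (B) holds at time $\tau$.

\medskip\noindent\textbf{Step 3: an estimate of Nash type.}
Condition (B) gives $(1+\delta)sD\ge I-(I+\delta^3L/s)^{-1}$. We combine this with (\ref{ap2}), (\ref{heat}) and the inequality $(1+\theta)^{-1}\le\delta+e^{-\delta\theta}$ for $\theta\ge0$. For every $\phi\in\mathbb R^\Lambda$,
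\begin{align}
s\langle\phi,T\phi\rangle&=\frac s2\sum_{j,k}T_{jk}\big(\phi_j^2+\phi_k^2-(\phi_j-\phi_k)^2\big)\notag\\
&\le C\delta\|\phi\|_2^2+\big(n^{-1}+r(\delta^4/s)\big)\|\phi\|_1^2.\label{nash}
\end{align}

Let $\varrho$ be either $P_l/W$ or $bb^*$, where $b$ is a fixed unit vector in the block $l$. Put $\psi=G\varrho^{1/2}$ and $\phi_j=|P_j\psi|^2$, and define $\tilde\phi$ in the same way from $G^*$. Let $\tau_\varrho$ be the minimum of $\tau$ and the first time at which
\begin{equation}\label{taub}
|\Tr\varrho G-\m|\ge\delta\qquad\hbox{or}\qquad\max\{\|\phi\|,\|\tilde\phi\|\}\ge\Psi/\delta .
\end{equation}
For $\varrho=P_l/W$ we have $\phi_j=T_{jl}$, $\tilde\phi_j=T_{lj}$ and $\tau_\varrho=\tau$. We claim that with probability at least $1-2e^{-10p}$
\begin{equation}\label{J}
\int_0^{\tau_\varrho}\|\phi\|_2^2\,dt\le(1+C\delta)\Psi,\qquad\int_0^{\tau_\varrho}\|\tilde\phi\|_2^2\,dt\le(1+C\delta)\Psi .
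\end{equation}
We prove the first bound. The proof of the second is the same, with $T$ transposed.

For $t<\tau_\varrho$, (\ref{ward}) gives $s\|\phi\|_1=1+O(\delta)$. By (\ref{dG}) and (\ref{X}), we have $d\phi=(T\phi+\Theta)dt+d\mathcal L$, where $\mathcal L$ is a martingale and
\[
\Theta_j=2\Re\Tr\psi^*P_jGU\psi+\sum_\beta\big(|P_jGY_\beta\psi|^2-|P_jGX_\beta\psi|^2\big).
\]
The bounds (\ref{ap1}) -- (\ref{ap3}) give $\|\Theta\|_1\le C\varepsilon/s^2$. For real $f$, the coefficient of $dB_\beta$ in $\langle f,d\mathcal L\rangle$ is $-2\Re\Tr\psi^*fGY_\beta\psi$. By (\ref{X}) and (\ref{ap3}), the sum of the squares of these coefficients is at most
\begin{equation}\label{qv}
C\big(\sigma^2+W^{-1}\max_k\|P_k\psi\|^2\big)\,|G^*f\psi|^2 .
\end{equation}
The first factor here is at most $C\Psi/(\delta W)$. Moreover,
\[
|G^*P_j\psi|^2\le C\Phi\phi_j/s,\qquad|G^*\phi\psi|^2\le Cs^{-2}\|\phi\|\,\|\phi\|_2^2 .
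\]
It\^o's formula and (\ref{nash}) now give
\[
d\big(s\|\phi\|_2^2\big)\le\Big(-(1-C\delta)\|\phi\|_2^2+\frac{2+C\delta}{s^2}\Big(\frac1n+r(\delta^4/s)\Big)+\frac{C\Psi\varepsilon}{\delta s}\Big)dt+2s\langle\phi,d\mathcal L\rangle .
\]
Put $\mathcal J=\int_0^t\|\phi\|_2^2\,dt'$. The last term has quadratic variation at most $C\Psi^2\mathcal J/(\delta^2W)$. By (\ref{exp}), with probability at least $1-e^{-10p}$ its integral never exceeds
\[
\delta\mathcal J+Cp\Psi^2/(\delta^3W)\le\delta\mathcal J+C\delta^2\Psi .
\]
Also $\int s^{-2}r(\delta^4/s)\,dt\le\delta^{-4}\R\le\delta\Psi$, and initially $s\|\phi\|_2^2\le C/\delta\le\delta\Psi$. Hence
\[
(1-C\delta)\mathcal J+s\|\phi\|_2^2\le(2+C\delta)/(ns)+C\delta\Psi .
\]
Since $s\|\phi\|_2^2\ge s\|\phi\|_1^2/n\ge(1-C\delta)/(ns)$ and $1/(ns)\le\Psi$, the claim (\ref{J}) follows.

\medskip\noindent\textbf{Step 4: the bound on $T$ in (C).}
Take $\varrho=P_l/W$. Then $(T\phi)_j\le\frac12\sum_k(T_{jk}^2+T_{kl}^2)$, and by (\ref{J}) its integral is at most $(1+C\delta)\Psi$. The bounds (\ref{ap1}) -- (\ref{ap3}) give $|\Theta_j|\le C\varepsilon\delta^{-3}\Psi/s$, whose integral is at most $C\delta^3\Psi$. The first factor in (\ref{qv}) is now at most $C\sigma^2$. So the quadratic variation of $\mathcal L_j$ is at most $C\int\sigma^2\Phi\Psi\,dt/s\le C\delta^{11}\Psi^2/K$. By (\ref{exp}), it is likely that
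\begin{equation}\label{T}
T_{jl}(\tau)\le(1+C\delta)\Psi\qquad\hbox{for all }j,l .
\end{equation}

\medskip\noindent\textbf{Step 5: the operator norm in (C).}
In each block choose $\lceil e^p\rceil$ uniform unit vectors, independent of each other and of the flow. Let $\mathcal B$ be the set of all these vectors. For $b\in\mathcal B$ write $\tau_b$, $\phi^b$, $\tilde\phi^b$ for the objects of Step 3 with $\varrho=bb^*$. Put $\tau'=\min_b\tau_b$ and $\Delta G(t)=G(t)-G(0)$.

By concentration on the sphere, $\langle b,G(0)b\rangle$ differs from its mean $g_l(0)$ by more than $\delta/2$ with probability at most $Ce^{-cW\delta^4}\le e^{-10p}$. So it is likely that
\begin{equation}\label{init}
|\langle b,G(0)b\rangle-\m|\le2\delta/3\qquad\hbox{for all }b\in\mathcal B.
\end{equation}
Condition on $\mathcal B$. For $b,b'\in\mathcal B$ and $t<\tau'$, the drift of $\langle b',Gb\rangle$ is at most $C\varepsilon/s$. By (\ref{X}) and (\ref{ap3}), its quadratic variation grows at rate at most $2W^{-1}\langle\tilde\phi^{b'},\phi^b\rangle+C\sigma^2/s$. On the events (\ref{J}), the integral of this rate is at most $C/K$. Apply (\ref{exp}) with error probability $Ce^{-10p}$ and take a union bound over the pairs. It is likely that
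\begin{equation}\label{entry}
|\langle b',\Delta G(t)b\rangle|\le C\sqrt{p/K}=C\delta^{5/2}\qquad\hbox{for all }b,b'\in\mathcal B,\ t\le\tau'.
\end{equation}

Say that a unit vector $b'$ \emph{detects} a vector $h$ in its block if $|\langle b',h\rangle|^2\ge p|h|^2/(4W)$. For fixed $h$ and uniform $b'$, this has probability at least $(1-p/4W)^{W-1}\ge e^{-p/2}$. The vectors $P_j\Delta G(\tau_b)b$ and $P_j\Delta G(\tau_b)^*b$ are independent of $\mathcal B\setminus\{b\}$. So each of them is detected by an element of $\mathcal B$, except with probability $\exp(-ce^{p/2})$. It is likely that all of them are detected.

Now let $b$ satisfy $\tau_b=\tau'$. By (\ref{entry}),
\begin{equation}\label{col}
|P_j\Delta G(\tau_b)b|^2+|P_j\Delta G(\tau_b)^*b|^2\le C\delta^5W/p\le C\Psi\qquad\hbox{for all }j.
\end{equation}
Together with (\ref{init}) and (\ref{entry}), this shows that neither inequality in (\ref{taub}) holds at time $\tau_b$. Hence $\tau'=\tau$. Consequently $\tau_b=\tau$ and (\ref{col}) hold for every $b\in\mathcal B$.

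Finally, a top right singular vector of $\Delta G(\tau)_{jk}$ is independent of $\mathcal B$. It is therefore likely to be detected by some $b\in\mathcal B$. Then (\ref{col}) gives $\|\Delta G(\tau)_{jk}\|^2\le C\Psi W/p\le C\delta^{-5}\Psi^2$. Thus (C) holds at time $\tau$.

\medskip
We have proved that it is likely that $\tau=\delta$ and (\ref{T}) holds. At $t=\delta$ the matrix $G^\circ$ is $G(z_*)$. So (A), (\ref{cmp}) and (\ref{T}) give the first three bounds of Theorem \ref{t:4}. The fourth then follows from Lemma \ref{l:plus}. \hfill$\Box$

\subsection{Proof of Theorem \ref{t:5}}
Take $\ell=1+\log n$. Let $\delta\to0$ so slowly that $W\ge\delta^{-41}\R\ell$ and, in the case $n\to\infty$, $K^2/n\to0$. If $n\to\infty$, let $\zeta$ be uniform on $[-K,K]$. If $n$ is constant, let $\zeta=0$; in this case the constants may depend on $n$. Let $\Omega$ be the event of Theorem \ref{t:4}. The probability of its complement is smaller than any fixed power of $(nK)^{-1}$.

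Let $\e_i$ be the eigenvectors of $H_N$, and put $G_*=G(z_*)$, $\eta=K/N$, $A_j=P_j-I/n$ and $\omega(x)=K^2/(x^2+K^2)$. We measure the departure of the eigenvectors from equidistribution by
\[
d_{ik}=n\sum_j|\langle\e_i,A_j\e_k\rangle|^2,\qquad d_i=\sum_kd_{ik}\,\omega(x_k),\qquad\mathcal Q=\sum_id_i\,\omega(x_i).
\]
We have $\sum\omega(x_k)\e_k\e_k^*=\eta\Im G_*$, and $\sum_jA_jAA_j\le\sum_jA_{jj}$ for $A\ge0$. Hence $d_i\le\Xi:=n\eta\max\|(G_*)_{jk}\|$. Always $\Xi\le n$, and $\Xi\le C\delta^{-3}$ on $\Omega$. Put $\langle x\rangle=(1+x^2)^{1/2}$ and
\[
V(\zeta)=\sum_i\langle x_i-\zeta\rangle^{-2},\qquad V_\omega(\zeta)=\sum_i\omega(x_i)\langle x_i-\zeta\rangle^{-2}.
\]
Theorem \ref{t:4}, Lemma \ref{l:crude} and Proposition \ref{p:Mi} give, for every fixed $q$ and every real number $\zeta$,
\begin{equation}\label{mom}
\|\Xi\|_{L^q}\le C\delta^{-3},\quad(\E\|g(z_*)-\m\|^q)^{1/q}\le C\delta,\quad\|V(\zeta)\|_{L^q}\le C,\quad\|V_\omega(\zeta)\|_{L^q}\le C\omega(\zeta).
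\end{equation}

\begin{lemma}\label{l:que}
We have $\E\mathcal Q\le C\delta K$. If $n$ is constant, then $\E\mathcal Q\le C\delta$.
\end{lemma}
\begin{proof}
All quantities in this proof are taken at $z_*$. We have
\[
\mathcal Q=n\eta^2\sum_j\Tr(A_j\Im G_*)^2=\frac{K^2}{2N}\,\Tr\Pi(T-\Re T^+).
\]
On $\Omega$ the row sums of $T$ are $n\Psi(1+O(\delta))$. So the last trace is at most $Cn\delta\Psi$, and $\mathcal Q\le C\delta K$. Off $\Omega$ we use $\mathcal Q\le n\sum\omega(x_i)$ and Proposition \ref{p:Mi}. This proves the first bound.

Let $n$ be constant, and put $u=g-\m$. Lemma \ref{l:crude} gives $(\E\|u\|^q)^{1/q}\le C/K$. Theorem \ref{t:4} and the row sums of $T$ give
\[
\|T_{jk}-\Psi\|_{L^2}+\|T^+_{jk}\|_{L^2}\le C\delta\Psi .
\]
The expressions (\ref{xi1}) -- (\ref{xi3}) have mean zero. The first two, with (\ref{stab}), yield
\[
\E u_j=O(K^{-2}),\qquad\E T^+_{jk}=O(1+\delta\Psi/K).
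\]
The imaginary part of the third yields, for fixed $k$,
\[
\nu(L\,\E T)_{jk}=O(1)-\sum_lS_{jl}c_{jl},\qquad c_{jl}=\E\{(v_l-\nu)T_{jk}-(v_j-\nu)T_{lk}\}.
\]
Here $c_{jl}=-c_{lj}=O(\Psi/K^2+\delta\Psi/K)=O(\delta\Psi/K)$. The potential of a unit current from $j$ to $l$ has oscillation at most $1/S_{jl}$, so $S_{jl}|(L^{-1})_{ij}-(L^{-1})_{il}|\le1$. Applying $L^{-1}$ and using the antisymmetry of $c_{jl}$, we get $\Pi\,\E T=O(\R+\delta\Psi/K)$. Therefore $\E\mathcal Q\le C(K^2\R/W+\delta)\le C\delta$.
\end{proof}

Put $z_i=\lambda_0+(\zeta+w_i)/N$ and $\mathsf g=N^{-1}\Tr G(z_1)$. Integrate by parts in
\[
\E\Big\{N^{-1}\Tr H_NG(z_1)\prod_{i\ge2}\s(w_i)\Big\}
\]
and use $\sum S_{jk}P_j\otimes P_k=n^{-1}I\otimes I+\sum S_{jk}A_j\otimes A_k$. We find that the left side of (\ref{loop}) equals
\[
-\E\Big\{\mathcal E_1\prod_{i\ge2}\s(w_i)+\sum_{i\ge2}\mathcal E_i\prod_{i'\ne1,i}\s(w_{i'})\Big\},
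\]
where, with $g=g(z_1)$,
\begin{align*}
\mathcal E_1&=(z_1-\lambda_0)\mathsf g+\frac1n\sum_{j,k}S_{jk}(g_j-\mathsf g)(g_k-\mathsf g),\\
\mathcal E_i&=\frac1{N^2W}\sum_{j,k}S_{jk}\Tr A_jG(z_1)A_kG(z_i)^2,\qquad i\ge2 .
\end{align*}
It suffices to show that all moments of $\s(w)$ are bounded and that all $\mathcal E_i\to0$ in $L^{1.1}$. We use the identity
\begin{equation}\label{split}
G(z_1)=\widehat G+N\,\frac{K^2+(\zeta+w_1)^2}{K^2}\sum_i\frac{\omega(x_i)\,\e_i\e_i^*}{x_i-\zeta-w_1},\qquad\widehat G=\Re G_*+\frac{\zeta+w_1}K\,\Im G_* .
\end{equation}

\medskip\noindent\textbf{The terms $\mathcal E_i$ with $i\ge2$.}
The blocks of $\widehat G$ have norm at most $CW\Xi/K$, and $\|\widehat G\|\le CN/K$. Also $|G(z_i)|^2\le CN^2V(\zeta)$. So $\widehat G$ contributes at most $C(\Xi+1)V(\zeta)/K$, which tends to zero in every $L^q$.

Since $\|S\|\le1$, the sum in (\ref{split}) contributes at most $CY$, where $Y=\sum_kd_k\langle x_k-\zeta\rangle^{-2}$. The mean of $\langle x-\zeta\rangle^{-2}$ over $\zeta$ is at most $C\omega(x)/K$ if $n\to\infty$, and at most $\omega(x)$ if $n$ is constant. In both cases Lemma \ref{l:que} gives $\E Y\le C\delta$. Moreover $Y\le\Xi V(\zeta)$. By H\"older's inequality and (\ref{mom}),
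\[
\E Y^{1.1}\le(\E Y)^{0.9}(\E Y^2)^{0.1}\le C\delta^{0.3}.
\]

\medskip\noindent\textbf{The term $\mathcal E_1$ and the moments of $\s$.}
Define $c_i=(n^{1/2}\langle\e_i,A_j\e_i\rangle)_j\in\mathbb R^\Lambda$, so that $\|c_i\|_2^2=d_{ii}$. By (\ref{split}),
\[
n^{-1/2}\|g-\mathsf g\|_2\le C\|g(z_*)-\m\|+C\|\mathcal F(\zeta)\|_2,\qquad\mathcal F(\zeta)=\sum_i\frac{\omega(x_i)\,c_i}{x_i-\zeta-w_1}.
\]
Suppose that $n$ is constant. Then Lemma \ref{l:crude} bounds all moments of $g_j(z_1)$, and hence those of $\s$ and $\mathcal E_1$. Also $\|\mathcal F(0)\|_2^2\le C\mathcal QV(0)\to0$ in probability. So $\mathcal E_1\to0$ in every $L^q$.

Suppose that $n\to\infty$. Up to sign, $\Re\mathcal F$ is the Hilbert transform of $\Im\mathcal F$. The M.~Riesz inequality for functions with values in a Hilbert space gives
\[
\int\|\mathcal F\|_2^q\,d\zeta\le C_q\int\|\Im\mathcal F\|_2^q\,d\zeta,\qquad1<q<\infty .
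\]
By the Cauchy--Schwarz inequality, $\|\Im\mathcal F\|_2^2\le CVY'$, where $Y'=\sum d_{ii}\,\omega(x_i)^2\langle x_i-\zeta\rangle^{-2}$. We have $\int Y'd\zeta\le\pi\mathcal Q$ and $Y'\le\Xi V_\omega$. Hence, by Lemma \ref{l:que} and (\ref{mom}),
\[
\frac1K\,\E\int\|\mathcal F\|_2^{2.2}\,d\zeta\le C\Big(\frac{\E\mathcal Q}K\Big)^{0.9}\Big(\frac1K\,\E\int V^{11}\,\Xi^2\,V_\omega^2\,d\zeta\Big)^{0.1}\le C\delta^{0.3}.
\]
The same Riesz inequality with $1$ in place of $c_i$, together with (\ref{split}), gives for $q\ge2$
\[
\E|\mathsf g|^q\le C+CK^{-1}\int\E V_\omega^q\,d\zeta\le C .
\]
Since $|z_1-\lambda_0|\le CK/N\to0$, we conclude that $\mathcal E_1\to0$ in $L^{1.1}$. This proves Theorem \ref{t:5}, and with it Theorem \ref{t:1}. \hfill$\Box$

\section{Proofs of Theorems \ref{t:2} and \ref{t:3}}
\subsection{Proof of Theorem \ref{t:2}}
Sufficiency is a case of Theorem \ref{t:1}. For necessity, pass to a subsequence along which $n$ is constant, $W/\R$ is bounded, and each $WS_{jk}$ has a limit in $[0,\infty]$. Join $j$ and $k$ by an edge if this limit is infinite. For fixed $n$, the number $\R$ is comparable to the inverse spectral gap of $L$. So the graph has $h\ge2$ connected components.

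Let $S^0$ be obtained from $S$ by moving the entries between different components onto the diagonal, keeping the row sums. Then $S-S^0=O(1/W)$. The matrix with profile $S^0$ is a direct sum of $h$ independent matrices. Each of them is a GUE matrix or satisfies the hypothesis of Theorem \ref{t:1}.

Now let $K$ be a large fixed number, $\eta=K/N$, and $F=\eta\Im\Tr G(\lambda_0+i\eta)=\sum\omega(x_i)$. For a sine process of any fixed density, the variance of $\sum\omega(x_i)$ tends, as $K\to\infty$, to
\[
(2\pi)^{-2}\int|\theta|\,\pi^2e^{-2|\theta|}\,d\theta=1/8 .
\]
Suppose that (\ref{Un}) holds for $S$. Proposition \ref{p:Mi} controls the distant eigenvalues. So, as $W\to\infty$ and then $K\to\infty$, the variance of $F$ tends to $1/8$ for $S$ and to $h/8$ for $S^0$. We obtain a contradiction by showing that these variances differ by at most $C/K$.

Consider the profile $S^0+\theta\dot S$, where $\dot S=S-S^0$ and $0\le\theta\le1$. Gaussian interpolation gives
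\[
\Big|\frac d{d\theta}\mathrm{Var}\,F\Big|\le2|\mathrm{Cov}(F,F')|+\frac{C\eta^2}{W^2}\,\E|G^2|^2,\qquad F'=\eta W\,\Im\sum_{j,k}\dot S_{jk}\,(\partial_zg_j)\,g_k .
\]
We have $|G^2|^2\le N\|v\|/\eta^3$. Since $\dot S\one=0$ and $\eta|\partial_zg_j|\le v_j$, we also have $|F'|\le C\|v\|\,\|g-\m\|$. Lemma \ref{l:crude} now gives $\mathrm{Var}\,F\le C$ and $\|F'\|_{L^2}\le C/K$. So the derivative is $O(1/K)$. \hfill$\Box$

\subsection{Proof of Theorem \ref{t:3}}
Apply Theorem \ref{t:4} with $\delta=\delta_0$ and $\ell=(A+4)\log N$ at the points of a grid of mesh at most $1/N$ in $[-2+\kappa,2-\kappa]$. Let the eigenvalue of $\e$ be within $1/N$ of the grid point $\lambda_0$. Then
\[
|P_j\e|^2\le2(K/N)\,\|G(z_*)_{jj}\|\le C/n .
\]
We finish as in \cite{LY}. Conjugating $H_N$ by independent Haar unitaries in the blocks preserves its law and the norms $|P_j\e|$, and makes the direction of $P_j\e$ uniform. A uniform unit vector $b\in\mathbb C^W$ satisfies $\PP\{|b_1|^2>\theta/W\}\le e^{-\theta/2}$. Take $\theta=2(A+3)\log N$ and a union bound over the $N^2$ entries of the eigenvectors. \hfill$\Box$

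\section{Appendix}
\subsection{Two quoted results}
The first is the case $\beta=2$ of the bulk convergence criterion of Bourgade and Huang \cite[Section 1.1]{BH}, in the form that we use.

\begin{proposition}\label{p:BH}
Let $\s_N(w)=b_N+\sum_i(x_i^{(N)}-w)^{-1}$, where $b_N$ is a real constant and the $x^{(N)}_i$ are $N$ random real points. Suppose that $\s_N$ satisfies (\ref{loop}), with $1$ in place of $\pi^2\rho(\lambda_0)^2$, for every $k\ge1$, uniformly on compact subsets of $\mathbb C\setminus\mathbb R$. Then $\sum_i\delta_{x_i^{(N)}}$ converges in distribution, for the vague topology, to the sine process of density $1/\pi$.
\end{proposition}

The second consists of the Wegner and Minami type estimates of Peled, Schenker, Shamis and Sodin \cite{PSSS}.

\begin{proposition}\label{p:Mi}
Let $H$ be the sum of a deterministic Hermitian $N\times N$ matrix and a block-diagonal matrix whose blocks are independent $W\times W$ GUE matrices with entry variance $1/W$. Let $\mathcal N(\mathcal I)$ be the number of eigenvalues of $H$ in an interval $\mathcal I$. There is an absolute constant $C$ such that for all $k\ge1$
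\[
\E\,\mathcal N(\mathcal I)(\mathcal N(\mathcal I)-1)\cdots(\mathcal N(\mathcal I)-k+1)\le(CN|\mathcal I|)^k .
\]
\end{proposition}
Since $S_{jj}\ge a$, this applies to $H_N/\sqrt a$ after conditioning on an independent part with profile $S-aI$.

\subsection{Martingale inequalities}
For a continuous real local martingale $\mathcal M$ with $\mathcal M(0)=0$ and for $\theta,q>0$, the exponential supermartingale gives
\begin{equation}\label{exp}
\PP\{\mathcal M(t)>\theta\langle\mathcal M\rangle_t+q/\theta\ \hbox{ for some }t\}\le e^{-2q}.
\end{equation}
We also use a variant of the matrix Freedman inequality (see \cite{Tr}).

\begin{lemma}\label{l:mat}
Let $Z$ be a Hermitian matrix process of size at most $n$, with $Z(0)=0$ and
\[
dZ=-(AZ+ZA)\,dt+\sum_\beta Z_\beta\,dB_\beta
\]
up to a stopping time $\tau$. Suppose that $A\ge0$ and $\sum Z_\beta^2\le h(t)I$, where $h$ is deterministic and $\int h\,dt\le V$. Then $\PP\{\|Z(\tau)\|>\epsilon\}\le2n\exp(-\epsilon^2/2V)$.
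\end{lemma}
\begin{proof}
Apply It\^o's formula to $\Tr\cosh\theta Z$ with $\theta>0$. The drift of $Z$ contributes $-2\theta\Tr(AZ\sinh\theta Z)\le0$. By convexity,
\[
\frac{\sinh b-\sinh b'}{b-b'}\le\frac{\cosh b+\cosh b'}2 .
\]
So the second-order term is at most $\frac12\theta^2\Tr\big(\cosh(\theta Z)\sum Z_\beta^2\big)$. Hence $\exp(-\frac12\theta^2\int_0^th)\,\Tr\cosh\theta Z$ is a supermartingale. Take $\theta=\epsilon/V$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BvH} A. Bandeira, R. van Handel, Sharp nonasymptotic bounds on the norm of random matrices with independent entries, Ann. Probab. 44 (2016).
\bibitem{Bi} P. Biane, On the free convolution with a semi-circular distribution, Indiana Univ. Math. J. 46 (1997).
\bibitem{BEYY} P. Bourgade, L. Erd\H{o}s, H.-T. Yau, J. Yin, Universality for a class of random band matrices, Adv. Theor. Math. Phys. 21 (2017).
\bibitem{BH} P. Bourgade, J. Huang, Loop equations characterize random matrix statistics, arXiv:2607.07617.
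\bibitem{BYY} P. Bourgade, H.-T. Yau, J. Yin, Random band matrices in the delocalized phase I, Comm. Pure Appl. Math. 73 (2020).
\bibitem{CPSS} G. Cipolloni, R. Peled, J. Schenker, J. Shapiro, Dynamical localization for random band matrices up to $W\ll N^{1/4}$, Comm. Math. Phys. 405 (2024).
\bibitem{Dr} R. Drogin, Localization of one-dimensional random band matrices, arXiv:2508.05802.
\bibitem{DYYY2} S. Dubova, K. Yang, H.-T. Yau, J. Yin, Delocalization of two-dimensional random band matrices, arXiv:2503.07606.
\bibitem{DYYY3} S. Dubova, F. Yang, H.-T. Yau, J. Yin, Delocalization of non-mean-field random matrices in dimensions $d\ge3$, arXiv:2507.20274.
\bibitem{ER} L. Erd\H{o}s, V. Riabov, The zigzag strategy for random band matrices, arXiv:2506.06441.
\bibitem{FZ} J. Fan, G. Zou, Poisson statistics of one-dimensional random band matrices, arXiv:2609.23389.
\bibitem{FM} Y. Fyodorov, A. Mirlin, Scaling properties of localization in random band matrices: a $\sigma$-model approach, Phys. Rev. Lett. 67 (1991).
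\bibitem{GR} P. Ghosal, G. Remy, Quantum unique ergodicity and the critical crossover for 1-d Gaussian band matrices, arXiv:2611.15085.
\bibitem{KS} R. Kyng, S. Sachdeva, Approximate Gaussian elimination for Laplacians: fast, sparse, and simple, FOCS 2016.
\bibitem{LY} X. Lai, F. Yang, Localization lengths for two-dimensional random band matrices: exponential lower bounds, arXiv:2609.24426.
\bibitem{Na} J. Nash, Continuity of solutions of parabolic and elliptic equations, Amer. J. Math. 80 (1958).
\bibitem{PSSS} R. Peled, J. Schenker, M. Shamis, S. Sodin, On the Wegner orbital model, Int. Math. Res. Not. (2019), arXiv:1608.02922.
\bibitem{SS} M. Shcherbina, T. Shcherbina, Universality for 1d random band matrices, Comm. Math. Phys. 385 (2021).
\bibitem{TSh} T. Shcherbina, Universality of the local regime for the block band matrices with a finite number of blocks, J. Stat. Phys. 155 (2014).
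\bibitem{SW} P. von Soosten, S. Warzel, Random characteristics for Wigner matrices, Electron. Commun. Probab. 24 (2019).
\bibitem{SYY} B. Stone, F. Yang, J. Yin, A random matrix model towards the quantum chaos transition conjecture, arXiv:2312.07297.
\bibitem{Tr} J. Tropp, Freedman's inequality for matrix martingales, Electron. Commun. Probab. 16 (2011).
\bibitem{We} F. Wegner, Disordered system with $n$ orbitals per site: $n=\infty$ limit, Phys. Rev. B 19 (1979).
\bibitem{YY} H.-T. Yau, J. Yin, Delocalization of one-dimensional random band matrices, arXiv:2501.01718.
\end{thebibliography}
\end{document}
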